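\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{rema}[defi]{Remark}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{theorem}{Theorem}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\End}{\operatorname{End}}

\title{A converse theorem for exponential Gauss--Manin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
Kontsevich has conjectured that a differential system whose $p$-curvatures are governed by a fixed Lagrangian variety is built from direct images $f_+(\mathcal Oe^g)$. This contains the Bombieri--Dwork conjecture. We reduce the first conjecture to the second for irreducible systems over $\overline{\mathbb Q}$ whose Lagrangian variety is reduced, exact, and satisfies explicit conditions in codimension one. More precisely, we prove that such a system, of any rank and in any number of variables, occurs in $f_+(Me^g)$ for a globally nilpotent connection $M$. For a class of systems of rank two, we obtain geometric origin without using the Bombieri--Dwork conjecture.
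\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $f:Y\to X$ be a morphism of smooth varieties and $g$ a regular function on $Y$. The cohomology modules of $f_+(\cO_Ye^g)$ are the exponential Gauss--Manin systems. For two polynomials in two variables, C.~Roucairol \cite{R1} computes their irregularity from a curve in the plane of values of $(f,g)$, made of the critical values and of the image of the divisor at infinity. The branches of this curve also give the exponential factors \cite{R2}. We study the inverse problem: to recognize these systems among all differential systems.

For $g=0$, the expected answer is arithmetic. N.~Katz \cite{K1} proves that Gauss--Manin systems are \emph{globally nilpotent}, that is, their $p$-curvature is nilpotent for almost all $p$. He also proves that this property implies regularity. The Bombieri--Dwork conjecture (see \cite{An}), in the form used here, says that an irreducible globally nilpotent connection over $\Qb$ is generically a summand of the Gauss--Manin connection of a smooth projective family.

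For general $g$, one considers the spectral variety of the $p$-curvature, which is Lagrangian by a theorem of T.~Bitoun \cite{Bi}. It usually depends on $p$ (see \cite{KO}). For $\cO e^g$, it is the Frobenius twist of the graph of $dg$. M.~Kontsevich \cite[Conjecture 4]{Ko} predicts that it is the Frobenius twist of a fixed cycle exactly when the system is obtained from modules $\cO e^g$ by direct and inverse images, subquotients and extensions.

The closest work known to us is that of C.~Dodd \cite{Do}. He constructs and classifies the modules attached to a smooth Lagrangian variety with $H^1_{dR}=0$, when a certain obstruction vanishes. Those modules are rigid. We make no assumption of rigidity or of cohomological vanishing.

\subsection{}
Let $X$ be a smooth connected projective variety of dimension $n\geq1$ over $\Qb$, and $F=\Qb(X)$. A \emph{system} is a finite-dimensional $F$-vector space $E$ with an integrable connection. It \emph{occurs} in a complex of $\mathcal D_X$-modules if it is a subquotient of the generic stalk of a cohomology module. After the choice of an integral model, the $p$-curvature $\psi(\delta)=\nabla_\delta^p-\nabla_{\delta^p}$ is defined modulo almost all $p$.

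Let $r$ be the rank of $E$ and let $g_1,\dots,g_r$ be the roots of a monic polynomial $P\in F[u]$. We say that $E$ has the \emph{phases} $g_i$ if, for almost all $p$ and all vector fields $\delta$ modulo $p$,
\begin{equation}\label{phase}
\det(\lambda-\psi(\delta))=\prod_{i=1}^r\big(\lambda-\delta(g_i)^p\big).
\end{equation}
The phases are \emph{distinct} if the forms $dg_i$ are distinct. This is Kontsevich's hypothesis at the generic point of $X$, for the reduced exact Lagrangian variety $\Sigma\subset T^*X$ which is the closure of the graphs of the $dg_i$. The hypersurface $P=0$ plays the role of Roucairol's curve.

Let $D$ be a prime divisor of $X$, and expand the $g_i$ in Puiseux series along $D$. We say that $E$ has no pole along $D$ if it extends to a vector bundle with connection at the generic point of $D$. In this case we write differentials in a local basis of $\Omega^1_X$. Otherwise we use a local basis of $\Omega^1_X(\log D)$.

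Two phases are \emph{tangent} along $D$ if all the coefficients of $d(g_i-g_j)$ have positive order. Then $g_i-g_j$ has a constant limit on $D$. If this limit is zero, the phases \emph{touch}. If not, they form a \emph{Reeb pair}. We use two conditions.
\begin{itemize}
\item[(A)] Along each $D$, each class $J$ of touching phases is of one of the following types.
\begin{itemize}
\item[--] \emph{Conical}: the $g_i-g_j$, for $i,j\in J$, span a $\Qb$-vector space of dimension at most $1$. This is automatic if $|J|\leq2$.
\item[--] \emph{Smooth}: $E$ has no pole along $D$, and the graphs of the $dg_i$, $i\in J$, form a smooth germ over a general point of $D$.
\end{itemize}
\item[(B)] For some $D$ and some $i$, all the $g_i-g_j$, $j\neq i$, have a pole along $D$.
\end{itemize}

\begin{theorem}\label{T1}
Let $E$ be an irreducible system with distinct phases which satisfy \textup{(A)} and \textup{(B)} and have no Reeb pair. Then there exist a smooth variety $Y$ over $\Qb$, a morphism $f:Y\to X$, a function $g\in\cO(Y)$ and a globally nilpotent connection $M$ on $Y$ such that $E$ occurs in $f_+(Me^g)$.
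\end{theorem}

For these systems, Kontsevich's conjecture therefore follows from the Bombieri--Dwork conjecture (Corollary \ref{BD}). The conditions hold for instance on $\mathbb P^n$ when $E$ has no pole on $\mathbb A^n$, $\Sigma$ is smooth in codimension one over $\mathbb A^n$, and the phases have distinct polar parts along the hyperplane at infinity.

Two sheets of $\Sigma$ in general position meet in codimension $n$. So Reeb pairs are exceptional for $n\geq2$, but usual on a curve. Let $c$ be a point of a curve $X$ which carries a Reeb pair. Let $w$ be a root of a local coordinate in which the $g_i$ are Laurent series, and $K$ a number field of definition. For almost all $p$, over the $p$-adic completion of $\cO_K((w))$, $E$ is a direct sum of lines $L_i$ with phases $g_i$ (Lemma \ref{split}). We ask that this splitting extend in part to the residue disc.
\begin{itemize}
\item[(S)] For each such $c$, each class $J$ of touching phases at $c$, and almost all $p$, the projector onto $\bigoplus_{i\in J}L_i$ involves only finitely many negative powers of $w$.
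\end{itemize}

\begin{theorem}\label{T2}
If $X$ is a curve, Theorem \ref{T1} remains true in the presence of Reeb pairs, provided that \textup{(S)} holds.
\end{theorem}

\begin{theorem}\label{T3}
Let $E$ be an irreducible system of rank two on a curve, with distinct phases $g_1,g_2$. Assume that $(g_1-g_2)^2$ is not a $d$-th power in $F$ for any $d\geq3$. If \textup{(S)} holds, then $E$ occurs in some $f_+(\cO_Ye^g)$.
\end{theorem}

Theorem \ref{rank2} lists all these systems. We do not prove Kontsevich's conjecture in full. In particular, we do not treat non-exact or non-reduced supports, and we do not know how to deduce (S) from \eqref{phase}.

\subsection{}
A direct image $f_+(Me^g)$ belongs to the algebraic family $f_+(Me^{\tau g})$, $\tau\in\mathbb G_m$, whose inverse Fourier transform in $\tau$ is regular. Our task is to reconstruct such a family from its fibre $E$ at $\tau=1$.

Over $\C$, one can multiply the exponential factors by $\tau$ and keep the Stokes data constant. This is an isomonodromic deformation \cite{JMU}, constructed in general by T.~Mochizuki \cite{Mo}; see also \cite{Sa} for the role of rescaling. It is usually transcendental. However, it is defined on the universal cover of $\C^*$, which is $\C$. So the algebraicity criterion of J.-B.~Bost \cite{Bo}, which extends \cite{CC} and \cite{An}, applies as soon as its Taylor series at $\tau=1$ has small denominators. The relation between integrality and algebraicity of isomonodromic deformations is studied by Y.~H.~J.~Lam and D.~Litt \cite{LL}.

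The main point is to obtain this bound on denominators from \eqref{phase}, which concerns one fibre and only holds modulo $p$. After some preliminaries (paragraph \ref{prel}), we construct a deformation with integral coefficients on each $p$-adic residue disc (paragraph \ref{loc}). These local deformations glue for $|\tau-1|<p^{-1/(p(p-1))}$, and this is enough for Bost's criterion (paragraph \ref{glob}). We then take the Fourier transform (paragraph \ref{four}) and study the case of rank two (paragraph \ref{two}).

\section{The $p$-curvature along a hypersurface}\label{prel}

Let $D$ be a prime divisor. We identify an integral model of its generic formal neighbourhood, after an \'etale base change, with $\operatorname{Spf}R[[t]]$. Here $R$ is a domain, smooth over $\mathbb Z$, with \'etale coordinates $y_1,\dots,y_{n-1}$. To \emph{enlarge} $R$ means to localize it or to pass to an \'etale extension. We do this finitely many times, independently of $p$. By Eisenstein's theorem, we may assume that the phases lie in $R((t^{1/m}))$ for some $m$.

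\subsection{The formal case}

\begin{lemm}\label{formal}
Let $E$ be a system with phases $g_i$, not necessarily distinct. After enlarging $R$, there is a decomposition
$$E\otimes R((t))=\bigoplus_\alpha N_\alpha[1/w_\alpha]\,e^{q_\alpha},\qquad w_\alpha=t^{1/m_\alpha},\quad q_\alpha\in R((w_\alpha)),$$
with the following properties.
\begin{enumerate}
\item $N_\alpha$ is a free $R[[w_\alpha]]$-module with an integrable logarithmic connection, whose exponents do not differ by non-zero integers.
\item The phases of $N_\alpha$ are those $g_i-q_\alpha$ which have no pole, and $q_\alpha$ is the mean of the corresponding $g_i$.
\item At every finite place, the projectors converge for small $t\neq0$ near any given point of the base.
\end{enumerate}
\end{lemm}

\begin{proof}
\begin{itemize}
\item[$\bullet$] Over an algebraic closure of $\operatorname{Frac}R$, this is the Turrittin--Levelt decomposition, with Deligne's lattices (see \cite{ABC}). We have to control its coefficients.

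Pass to a root $w$ of $t$ in which all the exponential factors $q_\beta$ are Laurent polynomials, and put $\vartheta=w\partial_w$. By truncating an adapted basis, we obtain an algebraic basis in which $\nabla_\vartheta=\vartheta+\operatorname{diag}(\vartheta q_\beta)+C$. The entries of $C$ are algebraic power series, which we may suppose in $R[[w]]$. The summand of index $\alpha$ is the graph of the solution $Z=(Z_\beta)_{\beta\neq\alpha}$ of
$$\vartheta(q_\beta-q_\alpha)Z_\beta=-\vartheta Z_\beta-C_{\beta\alpha}-\sum_{\gamma\neq\alpha}C_{\beta\gamma}Z_\gamma+Z_\beta\Big(C_{\alpha\alpha}+\sum_{\gamma\neq\alpha}C_{\alpha\gamma}Z_\gamma\Big).$$
Invert the leading coefficients of the $\vartheta(q_\beta-q_\alpha)$. The equation becomes $Z=w\Phi(Z,\vartheta Z)$, where $\Phi$ is a polynomial whose coefficients are algebraic series in $R[[w]]$. This is a contraction for the $w$-adic topology. At a finite place it is also a contraction on a small polydisc, since $\vartheta$ has norm at most $1$.

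So $Z$ has entries in $R[[w]]$ and converges. The lattices are generated by the projections of finitely many algebraic sections. Hence they are defined over $R[[w_\alpha]]$ after enlarging $R$.

\item[$\bullet$] On the summand with exponential factor $q_\beta$, the eigenvalues of $\psi(\vartheta)$ differ from $(\vartheta q_\beta)^p$ by series without pole. Comparing with \eqref{phase} for large $p$, we see that the phases of this summand are the $g_i$ with the same polar part as $q_\beta$. We may change $q_\alpha$ by an element of $R[[w_\alpha]]$, so we may take it to be their mean.\qedhere
\end{itemize}
\end{proof}

When $E$ has no pole along $D$, we make a different choice: there is one summand, $w=t$, $q=0$, and $N$ is the lattice on which the connection has no pole. By \eqref{phase}, the $dg_i$ and the $g_i$ then have no pole.

\subsection{The $p$-adic case}
Let $A$ be a $p$-adically complete ring without $p$-torsion, equipped with commuting derivations of coordinate or logarithmic type. The next lemma is a version of the classical $p$-adic decomposition theorems (see \cite{DR}). For a polynomial $f$, we write $f^{(p)}$ for the polynomial obtained by raising its coefficients to the power $p$.

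\begin{lemm}\label{split}
Let $N$ be a finite projective $A$-module with an integrable connection. Assume that, for some $\delta$, the characteristic polynomial of $\psi(\delta)$ is $\prod_Jf_J^{(p)}$, where the $f_J\in(A/p)[\lambda]$ are monic and pairwise comaximal. Then there is a unique horizontal decomposition $N=\bigoplus N_J$ such that $\psi(\delta)$ has characteristic polynomial $f_J^{(p)}$ on $N_J/p$.
\end{lemm}

\begin{proof}
Choose a polynomial $\epsilon_J$ congruent to $1$ modulo $f_J$ and to $0$ modulo the other factors. Let $z$ be a differential operator which lifts $\epsilon_J^{(p)}(\psi(\delta))$. It is central modulo $p$. By induction, using $[z^p,a]=\sum z^i[z,a]z^{p-1-i}$, the operator $z^{p^k}$ is central modulo $p^{k+1}$.

As $z^2=z$ on $N/p$, the sequence $z^{p^k}$ converges on $N$ to a projector, which is $A$-linear and horizontal. These projectors commute and lift the spectral projectors modulo $p$. Every horizontal summand is stable under $z$, which gives uniqueness.
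\end{proof}

\begin{defi}
For an $A$-module $N$ without $p$-torsion, we denote by $N\{s\}$ the set of series $\sum a_ms^m$ such that $a_m\in p^{-\lfloor m/(p(p-1))\rfloor}N$.
\end{defi}

The set $A\{s\}$ is a ring and is stable under $\partial_s$. A matrix over $A\{s\}$ is invertible as soon as its constant term is invertible over $A$.

\begin{lemm}\label{sol}
Let $N$ be a finite projective $A$-module, $\beta\in\End(N)[[s]]$ and $\nabla=\partial_s+\beta$. If $\nabla^p=0$ modulo $p$, then the solution of $\nabla G=0$, $G(0)=1$, lies in $\End(N)\{s\}$.
\end{lemm}

\begin{proof}
For $v\in N$, we have $Gv=\sum_m(-s)^m\nabla^mv/m!$. Now $\nabla^mv$ is divisible by $p^{\lfloor m/p\rfloor}$, and $v_p(m!)-\lfloor m/p\rfloor\leq m/(p(p-1))$.
\end{proof}

\section{Systems twisted by the exponential of their phases}\label{loc}

\subsection{Definitions}
From now on, $E$ satisfies the hypotheses of Theorem \ref{T1} or of Theorem \ref{T2}. We assume $r\geq2$, since for $r=1$ we can take $M=Ee^{-g_1}$. We put $\tau=1+s$.

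Fix $D$ and $\alpha$. Let $\Lambda$ be the $p$-adic completion of $R$, and write $w=w_\alpha$ and $N=N_\alpha\otimes\Lambda[[w]]$. Let $h_i=g_i-q_\alpha$ be the phases of $N$. Put $\vartheta=w\partial_w$ if $E$ has a pole along $D$, and $\vartheta=\partial_w$ otherwise. We assume that the $\vartheta(h_i-h_j)$, $i\neq j$, are non-zero with invertible leading coefficients. This will hold for the coordinates of paragraph \ref{glob}.

Let $\cA_w$ be the $p$-adic completion of $R((w))$. After adjoining a root of $w$, Lemma \ref{split} decomposes $N\otimes\cA_w$ into lines $L_i$ with phases $h_i$. We denote by $\bh$ the endomorphism which is multiplication by $h_i$ on $L_i$. It is Galois invariant, so $\bh\in\End(N\otimes\cA_w)$.

\subsection{A local factorization}

\begin{prop}\label{fact}
For almost all $p$, we have
$$\exp(-s\bh)=G^{-1}T,\qquad G\in\End(N\otimes\cA_w)\{s\},\quad T\in\End(N)[1/p][[s]],$$
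with $G=T=1$ at $s=0$. If $N$ has rank one, we can take $G=T=1$.
\end{prop}

\begin{proof}
In rank one, $\bh=0$ by the choice of $q_\alpha$. We treat the general case.
\begin{itemize}
\item[$\bullet$] \emph{We first split $N$ according to the classes of touching phases.} Each class is stable under the inertia group at $w=0$, because the limits of the $h_i$ and of the $dh_i$ are invariant.

If there is no Reeb pair, these are the tangency classes. Choose a combination $\delta$ of $\vartheta$ and the $\partial_{y_j}$ such that the values of the $\delta h_i$ at $w=0$ separate the classes. Invert the differences in $R$, and apply Lemma \ref{split} over $\Lambda[[w]]$ to $f_J=\prod_{i\in J}(\lambda-\delta h_i)$.

If there is a Reeb pair, (S) gives horizontal projectors on $N[1/w]$. They preserve $N$, since its exponents do not differ by non-zero integers.

So we may assume that there is only one class $J$. From here on, all derivations are $\Lambda$-linear. We will construct a finite projective $\Lambda[[w,s]]$-module $N_s$, with commuting operators $\nabla_\vartheta$ and $\nabla_s$, which reduces to $N$ at $s=0$ and has the phases $\tau h_i$ in the variables $(w,s)$.

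\item[$\bullet$] \emph{The conical case.} Let $\mu\in R[[w]]$ be the mean of the $h_i$. If $|J|=1$, take $N_s=N[[s]]e^{s\mu}$. Otherwise, the $h_i-\mu$ are constant multiples of one series $h$ of order $\kappa>0$. Inertia multiplies $h$ by constants. So, after enlarging $R$, we have $h=av^\kappa$, where $a\in R^\times$ and $v$ is a coordinate of $R[[w]]$.

The substitution $\varphi:v\mapsto\tau^{1/\kappa}v$ has integral coefficients for almost all $p$, and $\varphi^*h=\tau h$. Since the $p$-curvature commutes with inverse images, we can take
$$N_s=\varphi^*(Ne^{-\mu})\,e^{\tau\mu}.$$

\item[$\bullet$] \emph{The smooth case.} Here $w=t$, and we may assume $m=|J|\geq2$. The germ of $\Sigma$ has coordinates $(t^{1/m},y)$, and the $h_i$ are the branches of one function $h$ on it. At $t=0$, the vector $\partial/\partial t^{1/m}$ is a non-zero vertical vector of $T^*X$. As $\Sigma$ is Lagrangian, this covector is conormal to $D$. Hence $\xi=\partial_th$ has the form $\xi_0+\xi_1t^{1/m}+\cdots$ with $\xi_1\neq0$.

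We invert $\xi_1$. Twisting now by $e^{-\xi_0t}$, and at the end by $e^{\tau\xi_0t}$, we reduce to $\xi_0=0$. Then
$$t=\chi(\xi),\qquad h=\chi(\xi)\xi+H(\xi),\qquad H'=-\chi,$$
with $\chi,H\in R[[\xi]]$.

Let $\eta=\nabla_{\partial_t}$. By \eqref{phase} and the Cayley--Hamilton theorem, $\eta^{pm}N\subset(p,t^p)N$. So $\eta$ is topologically nilpotent and $\Lambda[[\eta]]$ acts on $N$. The polynomial $\prod_i(\lambda-\partial_th_i)$ divides $\chi(\lambda)-t$ in $R[[t,\lambda]]$, so that
\begin{equation}\label{CH}
\chi(\eta)^p=t^p\quad\text{on }N/p.
\end{equation}
On $N[[s]]$, define
$$t'=\tau^{-1}\big(t+s\chi(\eta)\big),\qquad\nabla_{t'}=\tau\eta,\qquad\nabla_s=\partial_s+t'\eta+H(\eta).$$
From $[\eta,t]=1$ and $H'=-\chi$, we get $[\nabla_{t'},t']=1$ and $[\nabla_s,t']=[\nabla_s,\nabla_{t'}]=0$. The operator $t'$ is topologically nilpotent and reduces to $t$ modulo $s$. It therefore makes $N[[s]]$ a finite projective $\Lambda[[t',s]]$-module with an integrable connection. This is $N_s$.

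To compute its $p$-curvature, we use Jacobson's formula $(a+b)^p=a^p+b^p+(\operatorname{ad}a)^{p-1}b$, valid when the $(\operatorname{ad}a)^kb$ commute. The derivative of order $p-1$ of $\chi=-H'$ vanishes modulo $p$. With \eqref{CH}, this gives
$$t'^p=\tau^{-p}\big(t^p+s^p\chi(\eta)^p\big)=t^p.$$
Put $a=\partial_s+\tau^{-1}t\eta$. Then $\nabla_s=a+[a,sH(\eta)]$. From $\tau a=\tau\partial_\tau+t\eta$ we obtain $\tau^pa^p=(\tau a)^p-\tau a=t^p\eta^p$. In particular $a^p$ commutes with $sH(\eta)$, and
$$\nabla_s^p=\tau^{-p}t^p\eta^p+\big(H(\eta)+\tau^{-1}s\chi(\eta)\eta\big)^p=\big(\chi(\eta)\eta+H(\eta)\big)^p.$$
Finally $\nabla_{t'}^p=\tau^p\eta^p$. Since $t'^p=t^p$, the eigenvalues of $\eta^p$ on $N_s/p$ are among the $(\partial_th_i)(t')^p$. Each occurs once, as it does at $s=0$. So the phases of $N_s$ are the $\tau h_i$.

\item[$\bullet$] \emph{We deduce the factorization.} Identify the module $N_s$ with $N[[s]]$, compatibly with reduction modulo $s$. Over $\cA_w[[s]]$ with a root of $w$ adjoined, Lemma \ref{split} decomposes $N_s$ into lines which deform the $L_i$. Let $\bh_s$ be multiplication by $h_i$ on the $i$-th line. It is defined over $\cA_w[[s]]$ and commutes with $\nabla_s$.

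On the $i$-th line, $\psi(\partial_s)=h_i^p$. Hence $(\nabla_s-\bh_s)^p=0$ modulo $p$. Let $G$ and $T$ be the fundamental solutions of $\nabla_s-\bh_s$ and of $\nabla_s$ which are equal to $1$ at $s=0$. Then $T\in\End(N)[1/p][[s]]$, and $G\in\End(N\otimes\cA_w)\{s\}$ by Lemma \ref{sol}. As $\bh_sG=G\bh$, we have $\nabla_s(G\exp(-s\bh))=0$. Thus $T=G\exp(-s\bh)$.\qedhere
\end{itemize}
\end{proof}

\section{Algebraicity of the rescaled system}\label{glob}

\subsection{Notations}
If $n\geq2$, take a general linear projection $X\dashrightarrow\mathbb P^{n-1}$ and blow up its finitely many base points. At these points $E$ has no pole and the $dg_i$ are distinct. So there is no tangent pair along the exceptional divisors, and the $dg_i$ remain distinct on the general fibre.

After an \'etale base change, which we take generically Galois, and the choice of an integral model, we obtain a smooth projective family of connected curves $\pi:\cX\to B=\operatorname{Spec}R$. If $n=1$, $\cX$ is simply a model of $X$. Our hypotheses hold along the horizontal divisors of $\cX$. Let $F'$ be the function field of $\cX$ over $\Qb$.

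The system $E\otimes F'$ is irreducible. Indeed, for $n\geq2$, the restriction of $E$ to an exceptional divisor is trivial. A subsystem of $E\otimes F'$ is determined by its restriction to this divisor, which is a constant subspace. So it is Galois invariant and comes from $E$.

Enlarging $R$, choose a finite set $Z$ of disjoint sections of $\pi$ with the following properties. The complement $U$ is affine and has \'etale coordinates $(x,y_1,\dots,y_{n-1})$. On $U$, the system $E$ is a free module with connection, the coefficients of $P$ are regular, and all the $g_i-g_j$ and $\partial_x(g_i-g_j)$, $i\neq j$, are invertible. For $c\in Z$, use Lemma \ref{formal} and put
$$E_c=E\otimes R((t_c)),\qquad\cV_c=\bigoplus_\alpha N_\alpha,\qquad Q_c=\bigoplus_\alpha q_\alpha\in\End(E_c).$$

By (B), at some $c_0\in Z$ there is a summand $N_{\alpha_0}$ of rank one. Fix a basis of it. Let $\lambda_k:E_{c_0}\to R$ be the coefficient of $w_{\alpha_0}^k$ in the corresponding component. This component is injective on $E\otimes F'$, because its kernel is a proper subsystem.

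The lattices $\cV_c$ extend $E|_U$ to a vector bundle $\cV$ on $\cX$. We multiply $\cV_{c_0}$ by a large negative power of $t_{c_0}$ and enlarge $R$, so that $R^1\pi_*\cV=0$ and $\pi_*\cV$ is free of rank $d>0$. By the injectivity above, we may also assume that some $\lambda_{k_1},\dots,\lambda_{k_d}$ form a basis of its dual. The natural projections and these forms define a map
$$\ell:\bigoplus_cE_c\longrightarrow\Big(\bigoplus_cE_c/\cV_c\Big)\oplus R^d,$$
whose restriction to $\Gamma(U,E)$ is bijective. So there is a unique series $e=\sum e_ms^m$, with $e_m\in\Gamma(U,E)\otimes\mathbb Q$, such that
\begin{equation}\label{defe}
\ell\big((\exp(-sQ_c)\,e)_{c\in Z}\big)=(0;0,\dots,0,1).
\end{equation}
This is the usual construction of a wave function in the theory of integrable systems.

As $e_0\neq0$, there are differential operators $P_1,\dots,P_r$ on $U$ such that the $P_je_0$ form a basis of $E$ on a dense affine open set $U'$. Let $W$ be the matrix with columns $P_je$. We let $\nabla_s=\partial_s$ on $E[[s]]$, and denote by
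$$\Omega=W^{-1}\nabla W$$
the matrix of the connection, in all the variables $(x,y,s)$, in this basis. Enlarging the ground ring, we fix an integral point $x_1$ of $U'$.

\subsection{Two known theorems}
The first is the deformation with constant Stokes data of \cite[\S4.4 and \S4.5.1]{Mo}. It is canonical, so its constructions over larger and larger discs glue.

\begin{theo}[Mochizuki]\label{moch}
Let $E$ be a meromorphic flat bundle on a complex manifold $V$, with poles on a smooth hypersurface $Z$. Assume that it has a good formal decomposition $\bigoplus N_\alpha[1/w_\alpha]e^{q_\alpha}$ along $Z$. Then there is a meromorphic flat bundle on $V\times\C$, with poles on $Z\times\C$, whose formal completion is $\bigoplus N_\alpha[1/w_\alpha]e^{\tau q_\alpha}$, where $\tau=e^z$, and which restricts at $z=0$ to $E$ with its decomposition.
\end{theo}

Goodness holds on $\cX(\C)$ once we invert in $R$ the leading coefficients of the exponential factors and of their differences.

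\begin{theo}[Bost]\label{bost}
Let $K$ be a number field and $V$ a smooth affine scheme over a ring of $S$-integers of $K$, with geometrically connected generic fibre and an integral point $v$. Let $\phi\in(\cO(V)\otimes\mathbb Q)[[s]]$. Assume that:
\begin{enumerate}
\item for almost all $p$, $\phi\in\cA_V\{s\}$, where $\cA_V$ is the $p$-adic completion of $\cO(V)$;
\item at every finite place, $\phi$ converges near $(v,0)$;
\item for every embedding of $K$ in $\C$, and with $s=e^z-1$, $\phi$ is the expansion of a meromorphic function on $V(\C)\times\C$ which is holomorphic near $z=0$.
\end{enumerate}
Then $\phi$ is algebraic over $K(V)(s)$.
\end{theo}

This is \cite[Theorem 3.4]{Bo}, applied to the germ of the graph of $\phi$ at $(v,0)$. The germ is analytic at all places. By (1), its size at $p$ is at least $p^{-2/(p(p-1))}$ for almost all $p$, and $\sum_p\log p/(p(p-1))$ converges. Finally, the complement of a proper analytic subset of $V(\C)\times\C$ has the Liouville property \cite[\S2.1.2]{Bo}.

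\subsection{The rescaled system is algebraic}

\begin{theo}\label{resc}
There exist an integer $\nu\geq1$ and a free $F'[\sigma,\sigma^{-1}]$-module $\cE$ with an integrable connection, whose fibre at $\sigma=1$ is $E\otimes F'$ and whose phases are the $\tau g_i$, where $\tau=\sigma^\nu$.
\end{theo}

Apply Lemma \ref{split} over the \'etale cover of $U$ which splits $P$. As in paragraph \ref{loc}, we get an endomorphism $\bg$ of $E\otimes\cA_U$ which is multiplication by $g_i$ on the line of phase $g_i$. The theorem rests on two lemmas.

\begin{lemm}\label{L1}
For almost all $p$, the matrix $\Gamma=\exp(-s\bg)W$ lies in $GL_r(\cA_{U'}\{s\})$, and the coefficients of $\Omega$ lie in $\cA_{U'}\{s\}$. At every finite place, $\Omega$ converges near $(x_1,0)$.
\end{lemm}

\begin{lemm}\label{L2}
Fix a complex embedding, and let $\cE^{an}$ be the flat bundle on $\cX(\C)\times\C$ given by Theorem \ref{moch}. Then $\Omega$ is the expansion of the matrix of its connection in a meromorphic basis, which is a holomorphic basis near $U'(\C)\times\{0\}$.
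\end{lemm}

\begin{proof}[Proof of Lemma \ref{L1}]
\begin{itemize}
\item[$\bullet$] By the uniqueness in Lemma \ref{split}, $\bg-Q_c$ acts on each summand at $c$ as the endomorphism $\bh$. So Proposition \ref{fact} gives
$$\exp\big(-s(\bg-Q_c)\big)=G_c^{-1}T_c.$$
Put $\tilde e=\exp(-s\bg)e$. Then $G_c\tilde e=T_c\exp(-sQ_c)e$.

Complete $\ell$ $p$-adically. Its restriction to $E\otimes\cA_U$ is still bijective. After inverting $p$, the coefficients of $T_c$ preserve the completion of $\cV_c$, and $T_{c_0}$ is the identity on the summand $\alpha_0$. So \eqref{defe} gives $\ell((G_c\tilde e)_c)=(0;0,\dots,0,1)$. Writing $G_c=\sum G_{c,j}s^j$, we obtain, for $m\geq1$,
$$\ell(\tilde e_m)=-\sum_{j=1}^m\ell\big((G_{c,j}\tilde e_{m-j})_c\big).$$
By induction on $m$, $\tilde e\in(E\otimes\cA_U)\{s\}$.

\item[$\bullet$] The connection $\nabla'=\exp(-s\bg)\circ\nabla\circ\exp(s\bg)$ is $\nabla+d(sg_i)$ on the line of phase $g_i$. It has integral coefficients, and its phases are the $\tau g_i$. The columns of $\Gamma$ are obtained by letting the $P_j$ act on $\tilde e$ through $\nabla'$. So $\Gamma\in GL_r(\cA_{U'}\{s\})$, and we conclude with
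\begin{equation}\label{gauge}
\Omega=\Gamma^{-1}\nabla'\Gamma.
\end{equation}

\item[$\bullet$] Now fix any finite place. Restrict $\cX$ to a small closed polydisc around $\pi(x_1)$. Choose $\varepsilon$ so small that the discs $|t_c|\leq\varepsilon$ are disjoint and avoid $x_1$, and that the data of Lemma \ref{formal} converge on the punctured discs.

Then $\ell$ extends continuously to the analytic sections of $E$ on the circles $|t_c|=\varepsilon$. By rigid GAGA for $\cV$, it is bijective on the Banach space of sections on the complement of the open discs. Its inverse is bounded, and so are the operators $Q_c$. Since $|1/j!|\leq p^j$, equation \eqref{defe} gives $\|e_m\|\leq C^{m+1}$ for some $C$. Hence $W$ and $\Omega$ converge near $(x_1,0)$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
Through the formal decomposition of $\cE^{an}$, the lattices $\cV_c$ define a holomorphic vector bundle $\cV^{an}\subset\cE^{an}$. Its direct image on $B(\C)\times\C$ is coherent, and the $\lambda_{k_j}$ define a morphism from this direct image to $\cO^d$.

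By base change, this morphism is an isomorphism near $z=0$. It is therefore an isomorphism outside a proper analytic subset. The inverse image of $(0,\dots,0,1)$ is a meromorphic section $e^{an}$ of $\cV^{an}$, holomorphic near $z=0$.

Identify the formal completion of $\cE^{an}$ along $s=0$ with $E[[s]]$ by
$$v\longmapsto\hat v=\sum_m(\nabla_s^mv)|_{s=0}\,s^m/m!.$$
In the formal decomposition at $c$, we have $\nabla_s=\partial_s+Q_c$, so $v$ is represented there by $\exp(-sQ_c)\hat v$. Thus the expansion of $e^{an}$ satisfies \eqref{defe}. By uniqueness on each fibre of $\pi$, it is equal to $e$. The $P_je^{an}$ form the required basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resc}]
\begin{itemize}
\item[$\bullet$] By the two lemmas and Theorem \ref{bost}, each coefficient of $\Omega$ is an algebraic function of $(x,y,\tau)$. The translation $z\mapsto z+2\pi i$ permutes the finitely many roots of its minimal polynomial which are meromorphic on $U'(\C)\times\C$.

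So, for some $\nu$, all the coefficients are single-valued meromorphic functions on $U'(\C)\times\C^*$, where $\sigma=e^{z/\nu}$ is the coordinate on $\C^*$. Being algebraic, they are rational. Their Taylor coefficients at $\sigma=1$ lie in $F'$, so they lie in $F'(\sigma)$.

\item[$\bullet$] The system defined by $\Omega$ is locally meromorphically equivalent to $\cE^{an}$, which has no pole over $U'$. Along each hypersurface of $U'\times\mathbb G_m$, it is therefore regular with trivial local monodromy. By \cite{De}, it extends to a free $F'[\sigma,\sigma^{-1}]$-module $\cE$ with connection. As $\Omega$ has no pole at $\sigma=1$, the fibre there is $E\otimes F'$.

\item[$\bullet$] It remains to compute the phases. The coefficients of $s^m$ in $\Gamma$ are integral for $m<p(p-1)$. By \eqref{gauge}, $\cE$ is isomorphic to $\nabla'$ modulo $(p,s^{p(p-2)})$. So the identity \eqref{phase} for $\cE$ and the $\tau g_i$ holds modulo $(\sigma-1)^{p(p-2)}$.

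Write this identity for a generic linear combination of the coordinate vector fields. The coefficients of both sides are rational functions of $\sigma$ of degree at most $Cp$, with $C$ independent of $p$, because $\psi$ is obtained by applying a fixed rational connection $p$ times. For large $p$, the two sides are therefore equal.\qedhere
\end{itemize}
\end{proof}

\begin{rema}
Let $X$ be a curve. If a module $\cE$ as in Theorem \ref{resc} exists and has no pole along $\{c\}\times\mathbb G_m$, then \textup{(S)} holds at $c$. Indeed, the values of the $d(\tau g_i)$ at $(c,1)$ separate the classes of touching phases, so Lemma \ref{split} applies over $\Lambda[[t,s]]$.
\end{rema}

\section{When the rank is arbitrary}\label{four}

We prove Theorems \ref{T1} and \ref{T2}. Let $\mathcal N$ be $\cE$ viewed as a module over $F'[\tau,\tau^{-1}]$. Its phases are the $\tau g_i$, each repeated $\nu$ times. Its fibre at $\tau=1$ contains $E\otimes F'$.

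\subsection{The Fourier transform is globally nilpotent}
Denote by $\partial_1,\dots,\partial_n$ the coordinate derivations of $F'$. By Lemma \ref{formal}, $\mathcal N$ is regular along $\tau=0$. After a finite extension of $F'$, it therefore has an $F'[\tau]$-lattice $L$ which is stable under $\tau\partial_\tau$ and the $\partial_j$.

Let $\widetilde M\subset\mathcal N$ be the holonomic $F'[\tau]\langle\partial_\tau\rangle$-module generated by $L$. We put
$$u=\partial_\tau,\qquad\partial_u=-\tau.$$
Choose a square-free $\Theta\in F'[u]$, divisible by $P$, such that $M^\circ=\widetilde M[1/\Theta]$ is free of finite rank over $F'[u,1/\Theta]$. It carries the integrable connection $(\partial_1,\dots,\partial_n,\partial_u)$.

\begin{prop}\label{nilp}
The connection $M^\circ$ is globally nilpotent.
\end{prop}

\begin{proof}
Choose a smooth $\mathbb Z$-algebra $S\subset F'$ and a free $S[\tau]$-model $L_S$ of $L$, stable under $\tau\partial_\tau$ and the $\partial_j$. After enlarging $S$ and $\Theta$, $M^\circ$ has a free model $M_S$ over $S[u,1/\Theta]$ which is generated, as a differential module, by the image of $L_S$.

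On $L_S/p$, we have $\psi(\tau\partial_\tau)=\tau^pu^p$. By the Cayley--Hamilton theorem, $L_S/p$ is killed by the operators
$$\prod_i(\tau^pu^p-\tau^pg_i^p)^\nu=\tau^{pr\nu}P(u)^{p\nu}\qquad\text{and}\qquad\prod_i\big(\partial_j^p-\tau^p(\partial_jg_i)^p\big)^\nu.$$
These operators are central modulo $p$, so they kill $M_S/p$. As $P(u)$ is invertible on this module, the first shows that $\partial_u^p=-\tau^p$ is nilpotent. The second then shows that $\partial_j^p$ is nilpotent.
\end{proof}

\subsection{The system $E$ as a direct image}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Consider the exact sequence
$$0\to M'\to\widetilde M\to M^\circ\to M''\to0.$$
The modules $M'$ and $M''$ are supported on $\Theta=0$. By Kashiwara's theorem, they are free over $F'[\tau]$. Moreover $M'=M_1[\tau]e^{\tau u}$, where $M_1$ is a connection over the \'etale algebra $F'[u]/\Theta$.

The connection $M_1$ is globally nilpotent. Indeed, on $M'$ we have $\psi(\partial_\tau)=u^p$ and $\psi(\partial_j)=\psi_{M_1}(\partial_j)+(\tau\partial_ju)^p$. Since $M'\subset\mathcal N$, each joint eigenvalue comes from some phase $\tau g_i$. The first formula gives $u=g_i$ for this eigenvalue. The second then shows that the corresponding eigenvalue of $\psi_{M_1}(\partial_j)$ is zero.

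For a module $Q$, put
$$\Phi(Q)=Q/(1-\tau)Q=Q/(\partial_u+1)Q.$$
This is the cohomology in degree $0$ of the direct image of $Qe^u$ along the $u$-line. The functor $\Phi$ is right exact, and $1-\tau$ is injective on $M''$. So the sequence
$$\Phi(M')\to\Phi(\widetilde M)\to\Phi(M^\circ)$$
is exact. Its middle term is the fibre of $\mathcal N$ at $\tau=1$. Viewed as a system over $F$, it contains $E$.

As $E$ is irreducible, it is a subquotient of $\Phi(M^\circ)$ or of $\Phi(M')=M_1e^u$. In the first case, take for $Y$ a smooth model of $\operatorname{Spec}F'[u,1/\Theta]$ and $M=M^\circ$. In the second, take a smooth model of $\operatorname{Spec}F'[u]/\Theta$ and $M=M_1$. In both cases, $f$ is the projection to $X$ and $g=u$.
\end{proof}

\begin{coro}\label{BD}
If the Bombieri--Dwork conjecture holds for the irreducible constituents of $M$, then $E$ occurs in an exponential Gauss--Manin system.
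\end{coro}

\begin{proof}
The system $E$ occurs in $f_+(M_0e^g)$ for some constituent $M_0$. By hypothesis and resolution of singularities, $M_0$ is generically a summand of a cohomology module of $h_+\cO_{Y'}$, where $h:Y'\to Y$ is projective and $Y'$ is smooth. By the decomposition theorem, a shift of $M_0$ is a summand of $h_+\cO_{Y'}$. By the projection formula, $E$ occurs in $(f\circ h)_+(\cO_{Y'}e^{g\circ h})$.
\end{proof}

\section{When the rank is two}\label{two}

Let $E$ be as in Theorem \ref{T3}, without assuming (S), and let $h=(g_1-g_2)/2$. Put $\phi=h$ if $h\in F$, and $\phi=h^2$ otherwise. We call \emph{standard} an irreducible connection of rank two on $\mathbb G_m=\operatorname{Spec}\Qb[y,y^{-1}]$ whose phases are $\pm y$ in the first case and $\pm\sqrt y$ in the second.

A standard connection $H$ is, up to a twist by $e^y$, confluent hypergeometric with rational parameters. Indeed, by Lemma \ref{formal}, it is regular at $0$, and $H$ or $He^y$ has irregularity $1$ at infinity. This module is irreducible with Euler characteristic $-1$, so it is hypergeometric \cite[Theorem 3.7.1]{K2}. Its parameters are exponents $a$ of the lattices of Lemma \ref{formal}. Evaluating $\psi(w\partial_w)$ at $w=0$ gives $a^p\equiv a$ for almost all $p$, so $a\in\mathbb Q$ by Kronecker's theorem.

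\begin{theo}\label{rank2}
Condition \textup{(S)} holds if and only if $E$ has one of the following forms, where $L$ is a connection of rank one and of finite order:
\begin{enumerate}
\item the direct image of $Le^{g_1}$ by a double cover of $X$;
\item $\phi^*H\otimes Le^{(g_1+g_2)/2}$, where $H$ is standard.
\end{enumerate}
\end{theo}

\begin{proof}
\begin{itemize}
\item[$\bullet$] In case (1), the lines $L_i$ are algebraic, so (S) holds. In case (2), a Reeb pair can only occur at a point $c$ with $\phi(c)\in\mathbb G_m$. The phases of $H$ are not tangent at $\phi(c)$. So Lemma \ref{split} splits $H$ over $\Lambda[[y-\phi(c)]]$, and (S) follows by inverse image.

\item[$\bullet$] Assume (S). Condition (A) is automatic, and (B) holds at a pole of $h$. Let $\cE$ be given by Theorem \ref{resc}; here $F'=F$. By Lemma \ref{formal}, the associated projective connection is irregular.

By a theorem of Loray, Pereira and Touzet \cite[Theorem E]{LPT}, such a connection of rank two either becomes reducible over a finite extension of the function field, or is projectively birationally equivalent to the inverse image of a connection on a curve. By specialization, these data can be taken over $\Qb$. We also use that a connection of rank one whose $p$-curvature vanishes for almost all $p$ has finite order \cite{CC}.

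\item[$\bullet$] In the first case, specialize a stable line at a place above $\sigma=1$. We see that $E$ becomes reducible over a finite Galois extension. It is then the sum of two lines, which are exchanged by the Galois group and are distinguished by their exponential factors at a pole of $h$. These lines have the phases $g_1$ and $g_2$. This gives (1).

\item[$\bullet$] In the second case, we may assume that the function field of the curve is algebraically closed in $F(\sigma)$. The projective $p$-curvature vanishes on the vector fields tangent to the fibres. So $\tau^2h^2$ belongs to this field.

Put $y=\tau h$ if $h\in F$, and $y=\tau^2h^2$ otherwise. By hypothesis, $\phi$ is not a proper power in $F$. By Kummer theory, the general fibre of $y$ is therefore irreducible, and the function field of the curve is $\Qb(y)$.

For a general point of $X$, the map $\sigma\mapsto y$ is an \'etale cover of $\mathbb G_m$ on which $\cE$ has no pole. So the projective connection on the curve has no pole on $\mathbb G_m$. It lifts to a connection $H$ on $\mathbb G_m$ with trivial determinant, whose phases are $\pm y$ or $\pm\sqrt y$.

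The projective equivalence between $\cE$ and $y^*H$ is horizontal, so it is regular along $\sigma=1$. Thus $E$ is the tensor product of $\phi^*H$ with a system of rank one, and $H$ is irreducible. Taking determinants shows that this system of rank one has the phase $(g_1+g_2)/2$. This gives (2).\qedhere
\end{itemize}
\end{proof}

Theorem \ref{T3} follows. A standard connection is a multiplicative convolution of hypergeometric modules of order one \cite[Theorem 5.3.1]{K2}, up to a twist by $e^y$. As its parameters are rational, it occurs in the direct image of some $\cO e^g$ from a finite cover of the space of integration. The same is then true of the systems (1) and (2), by generic base change and by passing to a cover which trivializes $L$.

\end{document}
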